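\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\P{\mathbb{P}}
\def\pr{\operatorname{pr}}\def\rk{\operatorname{rk}}\def\trdeg{\operatorname{trdeg}}
\def\Trop{\operatorname{Trop}}\def\Re{\operatorname{Re}}
\def\fp{\mathfrak{p}}\def\fq{\mathfrak{q}}\def\fm{\mathfrak{m}}

\title{Exponential-algebraic closedness in general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A guiding idea of Zilber is that the classical objects of complex analysis should be determined by their algebra. One writes down their algebraic properties in an infinitary logic, and hopes to find a single model in each uncountable cardinality. For covering maps viewed as two-sorted structures this has worked well: see \cite{Zil06} for the exponential function, and Harris' thesis \cite{Har14} for the $j$-function. There the covering sort is not a field, and the essential input comes from Galois theory. One of the directions proposed by Harris is to merge the two sorts, following Zilber's pseudo-exponentiation \cite{Zil05}.

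Once the sorts are merged, an equation may mix the arguments of the function with its values, and the main difficulty becomes the existence of solutions. For $j$ this is the subject of \cite{Asl26}. For the prototype $\langle\C,+,\cdot,\exp\rangle$ it is Zilber's \emph{exponential-algebraic closedness conjecture}. By Bays and Kirby \cite{BK18}, this conjecture implies that every definable subset of $\C$ is countable or cocountable. See \cite{Bay26,Dem26} for recent work around it.

Let $T=(\C^\times)^n$, and let $\Gamma\subset\C^n\times T$ be the graph of $z\mapsto w=e^z$. Let $V\subset\C^n\times T$ be an irreducible variety of dimension $n$. The conjecture says that $V$ meets $\Gamma$ whenever $V$ is free and rotund, two conditions which rule out the obvious obstructions. Throughout the paper:
\begin{itemize}
\item $X$ is the Zariski closure of the projection of $V$ to $\C^n$, and $d=\dim X$;
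\item $W$ is the geometric generic fibre of $V\to X$, a subvariety of the torus of dimension $e=n-d$;
\item $X$ is \emph{free} if no function $m\cdot z$ with $0\ne m\in\Z^n$ is constant on it.
\end{itemize}
The conjecture is known for $d=n$ by Brownawell and Masser \cite{BM17} (see also \cite{DFT21,AKM23}), and for $d=1$ by Mantova and Masser \cite{MM24}. Gallinaro \cite{Gal23} proved it when $X$ is linear and $V$ is a product. I know of no general result in the literature for non-linear $X$ with $1<d<n$.

We prove the conjecture, for all $n$ and $d$, as soon as \emph{one} of $X$ and $W$ is in general position. The other may be arbitrary. Let $X_\infty$ be the asymptotic cone of $X$, that is, the cone over its points at infinity in $\P^n$. Let $\Trop(W)$ be the tropical fan of $W$, for the trivial valuation on $\C(X)$.

\begin{thm}\label{main}
Suppose that $X$ is free and that one of the following holds.
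\begin{itemize}
\item[\rm(A)] For each cone $\sigma$ of $\Trop(W)$, the complex span of $\sigma$ meets $X_\infty$ only in $0$.
\item[\rm(M1)] The closure of $W$ in $\P^n$ meets each coordinate subspace of codimension $j$ in dimension at most $e-j$.
\item[\rm(M2)] $W$ is the zero set of $P_1,\dots,P_d\in\C[X][w^{\pm1}]$, supported in an $n$-dimensional lattice polytope $\Delta$. For each face of $\Delta$, the truncations of the $P_i$ to that face have a zero set of codimension at least $d$ in the torus over $\C(X)$.
\end{itemize}
Then $V\cap\Gamma$ is Zariski dense in $V$.
\end{thm}

A set of negative dimension is understood to be empty. The hypotheses are algebraic, and there is no Diophantine condition. Conditions (M1) and (M2) concern only the generic fibre, so $V$ may degenerate arbitrarily as $z\to\infty$. Condition (A) always holds if $d=n$, which recovers the theorem of Brownawell and Masser. For $d=1$, condition (M2) is the case of the theorem of Mantova and Masser in which the Newton polytope has full dimension.

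\begin{cor}\label{cor1}
Let $X\subset\C^n$ be irreducible of dimension $d\ge1$, and suppose that $X_\infty$ meets each rational subspace of dimension $n-d$ only in $0$. Then $V\cap\Gamma$ is Zariski dense in every irreducible $V$ of dimension $n$ which dominates $X$.
\end{cor}

\begin{cor}\label{cor2}
Let $V$ be any irreducible variety of dimension $n$ with $d\geq1$. There is a non-empty Zariski open set of $g\in\mathrm{GL}_n(\C)$ such that, whenever $gX$ is free, the points of $\Gamma$ are Zariski dense in $\{(gz,w):(z,w)\in V\}$.
\end{cor}

\begin{cor}\label{cor3}
Let $f_1,\dots,f_n\in\C(x_1,\dots,x_d)$ have transcendence degree $d$ and be $\Q$-linearly independent modulo $\C$. Let $(A_{ji})$ be a $d\times(n+1)$ matrix over $\C(x_1,\dots,x_d)$, all of whose $d\times d$ minors are non-zero. Then the solutions of
$$A_{j0}(x)+A_{j1}(x)e^{f_1(x)}+\dots+A_{jn}(x)e^{f_n(x)}=0\qquad(j=1,\dots,d)$$
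are Zariski dense in $\C^d$.
\end{cor}

We do not prove the full conjecture, and so we do not obtain quasiminimality. What is missing is described in \S\ref{ext}.

\subsection{Outline of this paper}

We place $V$, as the zero set of a function $t$, inside a variety $V'$ of dimension $n+1$ which meets $\Gamma$ in a transcendental curve $Y$. The problem is then to show that $t$ has zeros on $Y$. After some preliminaries, \S\ref{jen} sets up Nevanlinna theory on $Y$ using Brownian motion, following Carne \cite{Car86} and Atsuji \cite{Ats08}. If $t$ had few zeros, it would be exponentially small on a substantial part of $Y$. In the limit this gives a valuation, much as in the theory of globally valued fields \cite{BDHS24}. Ax's theorem, applied in the residue field, then shows that $Y$ is very close to solving an overdetermined system.

In \S\ref{over} we construct a subharmonic function which makes this impossible. The auxiliary polynomial there is modelled on the jet arguments of Noguchi, Winkelmann and Yamanoi \cite{NWY08}. The additional work is to make it detect approximate solutions as well as exact ones. The resulting second main theorem is in \S\ref{smt}, and Theorem \ref{main} is proved in \S\ref{exist}.

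\section{Preliminaries}

\subsection{Notation}

For a lattice $\Lambda\subseteq\Z^n$ with basis $m_1,\dots,m_s$, put $z_\Lambda=(m_i\cdot z)_i$, $w_\Lambda=(w^{m_i})_i$ and $\pr_\Lambda(z,w)=(z_\Lambda,w_\Lambda)$. We call $V$ \emph{rotund} if $\dim\pr_\Lambda V\ge\rk\Lambda$ for all $\Lambda$. We write $\theta_i=dw_i/w_i-dz_i$.

The letter $k$ denotes a countable algebraically closed subfield of $\C$, over which the varieties under discussion are defined. For a point $(z,w)$ with coordinates in an extension of $k$, put
$$\delta(\Lambda)=\trdeg_k k(z_\Lambda,w_\Lambda)-\rk\Lambda .$$
Valuations are real valued, and a bar denotes a residue. By \cite{BG84}, the vectors $(v(w_1),\dots,v(w_n))$, for valuations $v$ of $k(V)$ trivial on $k(X)$, form a finite union of rational cones of dimension $e$. This is $\Trop(W)$.

\subsection{Algebro-geometric background}

We use \cite[Theorem 3]{Ax71} in the following form. It also holds with $\C$ in place of $k$.

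\begin{thm}[Ax]\label{ax}
Let $\mathcal D$ be a set of $k$-derivations of a field containing $z$ and $w$, with $Dw_i=w_iDz_i$ for all $D\in\mathcal D$. Let $\rho$ be the rank of the matrix $(Dz_i)$, and let $\Lambda_0$ be the lattice of those $m$ for which every $D$ kills $m\cdot z$. Then $\delta(\Lambda_0)\le\delta(\Z^n)-\rho$.
\end{thm}

\begin{lem}\label{rot}
Each of {\rm(A)}, {\rm(M1)} and {\rm(M2)} implies that $V$ is rotund.
\end{lem}
\begin{proof}
Let $s=\rk\Lambda$ and $\pi(z)=z_\Lambda$. For each cone $\sigma$ of $\Trop(W)$ we have $\dim\pr_\Lambda V\ge\dim\pi(X)+\dim\pi(\sigma)$. In case (A), $X$ surjects onto the quotient of $\C^n$ by the span of a maximal cone, so this sum is at least $s$.

In case (M1), let $\Delta$ be the standard simplex. In both remaining cases, the closure of $W$ in the toric variety of $\Delta$ meets all orbits properly, and it meets every orbit closure of codimension $e$. So $\Trop(W)$ contains an open subset of every $e$-dimensional cone of the normal fan of $\Delta$ \cite[\S6.3]{MS15}. Hence $\dim\pi(\sigma)=\min(s,e)$ for some $\sigma$. Also $\dim\pi(X)\ge s-e$.
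\end{proof}

\subsection{Free curves}

\begin{dfn}
Let $V'\subset\C^n\times T\times\P^1$ be closed and irreducible of dimension $n+1$, with last coordinate $t$. A \emph{free curve} in $V'$ is an irreducible component $Y$ of the analytic set $\{(z,t):(z,e^z,t)\in V'\}$ on which no $m\cdot z$ with $m\neq0$ is constant.
\end{dfn}

By Theorem \ref{ax}, the functions $z$ and $w=e^z$ on $Y$ have transcendence degree at least $n+1$. So $Y$ is Zariski dense in $V'$, the function $t$ is algebraic over $\C(z,w)$, and $Y$ really is a curve. We replace $Y$ by its normalisation. Then $z:Y\to\C^n$ is proper, and $F=k(V')$ is a field of meromorphic functions on $Y$.

The field $F$ is closed under $f\mapsto f'=df/dz_1$. Indeed, consider the derivations of $F$ annihilating all the $\theta_i$. A function killed by all of them is constant on $Y$. So by Theorem \ref{ax} they form a one-dimensional space, which must be the tangent direction of $Y$.

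Until \S\ref{exist} we fix $V'$ and $Y$, and $X$ denotes the Zariski closure of $z(Y)$.

\section{Nevanlinna theory on a free curve}\label{jen}

\subsection{Jensen measures}

Give $Y$ the metric pulled back by $z$, with area form $dA$ and Laplacian $\nabla^2$. Let $\xi=z'/\|z'\|$ be the unit tangent, which matters only up to a scalar. Fix a smooth probability measure $\mu_0$ supported in a small disc in $Y$. For large $R$ put
$$\zeta=z/R,\qquad b_R=12R^{-2}(1-\|\zeta\|^2)^{-2}\qquad\text{on }Y_R=\{\|z\|<R\}.$$

\begin{lem}\label{meas}
There is a continuous function $G_R\ge0$ on $Y_R$ such that $\mu_R=b_RG_R\,dA$ is a probability measure, and such that every subharmonic $u\not\equiv-\infty$ on $Y$ satisfies
\begin{equation}\label{J}
\int u\,d\mu_R-\int u\,d\mu_0=\int_{Y_R}G_R\,\nabla^2u\,dA .
\end{equation}
Here $\nabla^2u\,dA$ is the Riesz measure of $u$. Moreover $\int|\log(1-\|\zeta\|^2)|\,d\mu_R=O(1)$.
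\end{lem}
\begin{proof}
Run the Brownian motion with generator $\nabla^2$ and initial law $\mu_0$, and kill it at rate $b_R$. It does not hit the branch points of $z$, which form a discrete set. Put $D=R^2-\|z\|^2$. Since $\nabla^2\|z\|^2=4$, we have
$$\nabla^2(1/D)\le 4/D^2+8\|z\|^2/D^3\le b_R/D .$$
So $1/D$, extended by $0$ after the killing, is a supermartingale. The probability that $D$ falls to $\epsilon R^2$ before the killing is therefore at most $2\epsilon$. In particular, the motion is almost surely killed inside the relatively compact set $Y_R$.

Let $G_R$ be the density of its expected occupation measure. Then $\mu_R$ is the law of the point where it is killed, and \eqref{J} is Dynkin's formula. The last assertion follows from the tail bound just obtained.
\end{proof}

For a smooth function $\Psi$ on $\C^n$ with Levi form $L_\Psi$, formula \eqref{J} gives
\begin{equation}\label{levi}
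\int\Psi(\zeta)\,d\mu_R-\Psi(0)=\tfrac13\int(1-\|\zeta\|^2)^2L_\Psi(\zeta;\xi)\,d\mu_R+o(1).
\end{equation}
Taking $\Psi=\|\zeta\|^2$ yields $\int\|\zeta\|^2d\mu_R\ge\frac15-o(1)$. Since $\Re\sum\zeta_i^2$ is harmonic, half of this comes from $\Re\zeta$. Thus for some $c>0$,
\begin{equation}\label{big}
\int\|\Re z\|\,d\mu_R\ge cR,\qquad\text{while}\qquad\int\Re z\,d\mu_R=O(1).
\end{equation}

\subsection{Characteristic functions}

For a non-zero meromorphic function $f$ on $Y$ define
$$N_R(f)=2\pi\sum_{y\in Y_R,\ f(y)=0}\operatorname{ord}_y(f)\,G_R(y),\qquad T_R(f)=\int\log^+|f|\,d\mu_R+N_R(1/f).$$
By \eqref{J},
\begin{equation}\label{fmt}
\int\log|f|\,d\mu_R=N_R(f)-N_R(1/f)+O(1).
\end{equation}
For non-constant $f$ we get the first main theorem, $T_R(1/(f-a))=T_R(f)+O(1)$. Because $\mu_0$ has bounded density, the inequality $N_R(f-a)\le T_R(f)+O(1)$ holds uniformly in $a\in\C$.

\begin{lem}\label{ldl}
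Let $0\neq f\in\C(V')$. Then $T_R(f)=O(R)$, and $T_R(f)=O(\log R)$ if $f\in\C(X)$. Furthermore
$$\int\log^+\frac{|f'|}{|f|\,\|z'\|}\,d\mu_R=O(\log R).$$
\end{lem}
\begin{proof}
As $f$ is algebraic over $\C(z,w)$, it is a quotient of holomorphic functions bounded by $e^{C(1+\|z\|)}$. If $f\in\C(X)$, it is a quotient of polynomials in $z$. The first two claims follow from \eqref{fmt}.

For the third we may assume that $f$ is non-constant. Put
$$\varphi=\frac{|f'|^2}{\|z'\|^2|f|^2(1+\log^2|f|)}.$$
Then $\varphi\,dA$ is the pull-back by $f$ of a finite measure $\nu$ on $\C$. So
$$\int\frac{\varphi}{b_R}\,d\mu_R=\int\varphi\,G_R\,dA=\frac1{2\pi}\int N_R(f-a)\,d\nu(a)=O(R).$$
Twice the integrand in the lemma is at most $\log^+(\varphi/b_R)+\log^+b_R+\log(1+\log^2|f|)$. By concavity of the logarithm and Lemma \ref{meas}, each of these has integral $O(\log R)$.
\end{proof}

\subsection{Limit valuations}

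\begin{pro}\label{val}
Let $\lambda_R\ge0$ be functions on $Y$ with $cR\le\int\lambda_R\,d\mu_R<\infty$ along a sequence $R\to\infty$, where $c>0$. Let $\tilde\mu_R$ be the probability measure proportional to $\lambda_R\mu_R$. Then $\lambda_R\to\infty$ in $\tilde\mu_R$-probability. Along a subsequence, the law of
$$\bigl(-\log|f|/\lambda_R\bigr)_{f\in F^\times}$$
under $\tilde\mu_R$ converges weakly to a probability measure on $\R^{F^\times}$. Almost every point $v$ for this measure is a valuation of $F$, trivial on $k(X)$, such that
\begin{equation}\label{der}
v(f')\ge v(f)+\min_iv(z_i')\qquad\text{for all }f\in F.
\end{equation}
If $T_R(f)=o(R)$ along the sequence, then $v(f)=0$ almost surely.
\end{pro}
\begin{proof}
For any function $\psi\ge0$ and any $A>0$ we have
$$\tilde\mu_R(\psi>A\lambda_R)\le\frac1{AcR}\int\psi\,d\mu_R .$$
So $\psi/\lambda_R$ is bounded in probability if the integral is $O(R)$, and it tends to $0$ in probability if the integral is $o(R)$. Taking $\psi=1$ gives the first claim.

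Next, $\int|\log|f||\,d\mu_R\le2T_R(f)+O(1)$. Since $F$ is countable, Lemma \ref{ldl} and Prokhorov's theorem give a convergent subsequence. The remaining assertions are countably many closed conditions on $v$. They follow from the triangle inequality and Lemma \ref{ldl}.
\end{proof}

\section{Overdetermined varieties}\label{over}

\begin{dfn}
Let $\Lambda\ne0$ be a lattice, and let $X_\Lambda$ be the Zariski closure of $z_\Lambda(Y)$. An irreducible $k$-variety $Z\subset X_\Lambda\times(\C^\times)^{\rk\Lambda}$ dominating $X_\Lambda$ is \emph{minimally overdetermined} if $\dim Z<\rk\Lambda$, while $\dim\pr_{\Lambda'}Z\ge\rk\Lambda'$ for every $\Lambda'\subset\Lambda$ of smaller rank.
\end{dfn}

Fix such a $Z$. In this section only, we write $n,z,w,X$ for $\rk\Lambda,z_\Lambda,w_\Lambda,X_\Lambda$, and we put $d=\dim X\ge1$.

Reorder the coordinates so that $z_1,\dots,z_d$ is a transcendence basis of $K=k(X)$. Extend $\partial_a=\partial/\partial z_a$, for $a\le d$, to $K[w^{\pm1}]$ by $\partial_aw_i=w_i\partial_az_i$. These derivations commute, they do not raise the degree in $w$, and they span the common kernel of the $\theta_i$. Let $\fp\subset K[w^{\pm1}]$ be the ideal of $Z$, and let $\kappa=k(Z)$.

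\subsection{Algebraically}

\begin{lem}\label{rank}
Let $Z'\subseteq X\times T$ be an irreducible $k$-variety containing $Z$. Then the forms $\theta_i$ have rank $\min(n,\dim Z')$ at the generic point of $Z'$.
\end{lem}
\begin{proof}
Suppose that their rank $r$ is less than both $n$ and $\dim Z'$. Apply Theorem \ref{ax} to the derivations of $k(Z')$ annihilating them, for which $\rho=\dim Z'-r>0$. We get a lattice $\Lambda_0$ of rank less than $n$ with $\delta(\Lambda_0)\le r-n<0$. Then $\dim\pr_{\Lambda_0}Z<\rk\Lambda_0$, contrary to minimality.
\end{proof}

Taking $Z'=Z$, we see that no non-zero combination of the $\partial_a$ is tangent to $Z$. So there are $g_1,\dots,g_d\in\fp\cap k[X][w^{\pm1}]$ with $\det(\partial_ag_b)\notin\fp$.

Let $\fm$ be the maximal ideal of $\kappa[[s_1,\dots,s_d]]$. Taylor expansion is the ring homomorphism
$$\mathcal T:K[w^{\pm1}]\to\kappa[[s]],\qquad\mathcal Tf=\sum_\alpha(\partial^\alpha f\bmod\fp)\,s^\alpha/\alpha! .$$

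\begin{lem}\label{aux}
For each integer $M\ge1$ there are integers $D,L\ge1$ and finitely many $Q_j\in k[X][w]$, of degree at most $D$ in $w$, such that
$$\fm^L\subseteq(\mathcal TQ_j)_j\subseteq\fm^{MD}.$$
\end{lem}
\begin{proof}
Put $N=MD$. The polynomials in $K[w]$ of degree at most $D$ form a $K$-space of dimension at least $D^n/n!$. Their image modulo $\fp$ has dimension $O(D^{n-d-1})$, because $\dim Z<n$.

By the Leibniz rule, the map $Q\mapsto\partial^\alpha Q\bmod\fp$ is $K$-linear on those $Q$ whose derivatives of order less than $|\alpha|$ lie in $\fp$. So requiring $\partial^\alpha Q\in\fp$ for all $|\alpha|<2N$ imposes $O(M^dD^{n-1})$ linear conditions. For large $D$ there is a solution $Q\ne0$.

Let the $Q_j$ be the $\partial^\alpha Q$ with $|\alpha|\le N$, multiplied by a common denominator from $k[X]$. Then $\mathcal TQ_j\in\fm^N$. Suppose that they do not generate an ideal containing a power of $\fm$. Then they all vanish on a non-constant formal arc $s(x)\in\bar\kappa[[x]]^d$ through the origin.

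Let $\fq\subseteq\fp$ be the kernel of $f\mapsto(\mathcal Tf)(s(x))$. It is a prime ideal, and it defines a variety $Z'\supseteq Z$. The derivation $d/dx$ is non-zero on $k(Z')$ and annihilates the $\theta_i$. By Lemma \ref{rank}, the $\theta_i$ therefore have rank $n$ on $Z'$. This means that the $\partial_a$ span the normal space to $Z'$ at its generic point.

Since $\partial^\alpha Q\in\fq$ for $|\alpha|\le N$, it follows that $Q$ has multiplicity greater than $N$ at $\fq$. This is impossible for a non-zero polynomial over $K$ of degree at most $D\le N$.
\end{proof}

\subsection{Analytically}

Let $H=(H_1,\dots,H_l)$ generate the ideal of $Z$ in $k[X][w^{\pm1}]$. We regard elements of this ring as holomorphic functions on $X$, and on $Y$, by putting $w=e^z$.

\begin{pro}\label{psh}
For every $\epsilon>0$ there are an element $q\in k[X][w^{\pm1}]$ not in $\fp$, a constant $C\ge1$, and a subharmonic function $u\not\equiv-\infty$ on $Y$ with the following properties. Put $B=2+\|z\|+\sum_i(|w_i|+|w_i|^{-1})+|q|^{-1}$.
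\begin{itemize}
\item[\rm(i)] $u\le\epsilon\|z\|+C\log(2+\|z\|)$ on $Y$.
\item[\rm(ii)] $u\le\log\|H\|+C\log B$ wherever $q\neq0$ and $\|H\|\le B^{-C}$.
\end{itemize}
\end{pro}
\begin{proof}
Apply Lemma \ref{aux} with $M\ge2/\epsilon$. Put $N=MD$, and write $Q$ for the vector $(Q_j)$. The function $N^{-1}\log\|Q\|^2$ satisfies (i). However, near an approximate solution of $H=0$, the vector $Q$ has only an approximate zero of order $N$. We shall make these zeros exact by a local modification.

\emph{Local estimates.} For each $a\le d$ there is a congruence
\begin{equation}\label{cong}
s_a^L\equiv\sum_jA_{aj}(s)\,\mathcal TQ_j\pmod{\fm^{L+1}},\qquad A_{aj}\in\kappa[s].
\end{equation}
Lift the coefficients of the $A_{aj}$ to the local ring at $\fp$. Choose $q\notin\fp$ so that the following hold on the open set $U=\{q\ne0\}$ of $X\times T$:
\begin{itemize}
\item $z_1,\dots,z_d$ are \'etale coordinates on $X$;
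\item the lifted coefficients and $1/\det(\partial_ag_b)$ are regular;
\item the finitely many memberships of $\fp$ expressed by \eqref{cong} and by $\mathcal TQ_j\in\fm^N$ hold in the ideal generated by $H$.
\end{itemize}
The $\partial_a$ are polynomial vector fields in the coordinates $z,w^{\pm1},q^{-1}$ of $U$, and the graph of $\exp$ over $X$ is an integral manifold.

Let $c\in X$ satisfy $q(c)\ne0$. Write $B=B(c)$, $\gamma=\|H(c)\|$ and $s_a=z_a-c_a$. The constants $C_1,C_2,\dots$ below do not depend on $c$, and $B\geq2$. By Cauchy's existence theorem, $s$ is a coordinate on a ball $\|s\|\le B^{-C_1}$ in $X$, on which $B(\cdot)$ varies by at most a factor $2$. By the inverse function theorem we may assume that $g=(g_b)$ is injective on this ball.

Write $Q=Q^{\rm low}+\tilde Q$, where $Q^{\rm low}$ is the Taylor polynomial of degree $N-1$ at $c$. After increasing $C_1$, Cauchy's estimates and \eqref{cong} give on the ball
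$$\|Q^{\rm low}\|\le B^{C_2}\gamma,\qquad\|\tilde Q\|\le B^{C_2}\|s\|^N,\qquad\|s\|^L\le B^{C_2}\bigl(\|Q\|+\gamma+\|s\|^{L+1}\bigr).$$

\emph{Centres.} Put $\varrho=B^{-C_3}$ with $C_3>\max(C_1,C_2)+1$. Take $C_3$ so large that the ball $\|s\|\le\varrho$ has diameter less than both $1$ and the diameter of $z(Y)$. On this ball,
$$\|Q\|\ge\tfrac12B^{-C_2}\|s\|^L-\gamma .$$
Put $\eta=B^{-C_2}\varrho^L/16$, and choose $\varrho'=B^{-C_4}<\varrho$ with $B^{C_2}\varrho'^N\le\eta/8$.

Call $c$ a \emph{centre} if $g(c)=0$ and $\gamma\le B^{-C_5}$. Here $C_5$ is so large that, on the shell $\varrho'\le\|s\|\le\varrho$ around a centre,
$$\|Q\|\ge\tfrac14B^{-C_2}\|s\|^L\ge2\|Q^{\rm low}\|,\qquad\text{and hence}\qquad\tfrac12\|Q\|\le\|\tilde Q\|\le2\|Q\| .$$

The balls $\|s\|\le\varrho$ around distinct centres are disjoint. Indeed, if two of them meet, then both centres lie in the double of the larger one, where $g$ is injective. The centres are isolated points of the analytic set $\{g=0\}\subset X$, so the family of balls is locally finite.

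\emph{Gluing.} Define a function $\Phi$ on $X$ by
$$\Phi=\begin{cases}
\|Q\|^2&\text{outside the balls around the centres},\\
\max(\|Q\|^2,\eta\|\tilde Q\|)&\text{where }\varrho'\le\|s\|\le\varrho,\\
\eta\|\tilde Q\|&\text{where }\|s\|\le\varrho'.
\end{cases}$$
On $\|s\|=\varrho$ we have $\|Q\|\ge4\eta$, so $\|Q\|^2>\eta\|\tilde Q\|$. On $\|s\|=\varrho'$ we have $0<\|Q\|\le\eta/4$, so $\|Q\|^2<\eta\|\tilde Q\|$. Hence $u=N^{-1}\log\Phi$ pulls back to a subharmonic function on $Y$. Since $\eta\|\tilde Q\|\le\|s\|^N\le1$ on each ball, (i) holds, and $u\le\log\|s\|$ on each inner ball.

For (ii), let $z\in X$ satisfy $\|H(z)\|\le B(z)^{-C}$ with $C$ large. Each $g_b$ is a combination of the $H_j$. So the inverse function theorem gives a zero $c$ of $g$ within distance $B(z)^{C_6}\|H(z)\|$ of $z$, and $\|H(c)\|\le B(z)^{C_7}\|H(z)\|$. Thus $c$ is a centre and $z$ lies in its inner ball, which gives (ii).

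Finally, if $z(Y)$ meets one of the balls, then by connectedness it meets the boundary of that ball, where $u$ is finite. If it meets none, then (ii) is vacuous and we take $u=0$ instead.
\end{proof}

\section{A second main theorem}\label{smt}

We return to the notation of \S\ref{jen}.

\subsection{Proximity}

\begin{dfn}
A valuation $v$ of $F$, trivial on $k(X)$, is \emph{tight} if there is a lattice $\Lambda_1$ with $v(w^m)=0$ for all $m\in\Lambda_1$ and
$$\trdeg_kk(\bar z,\bar w_{\Lambda_1})\le\rk\Lambda_1 .$$
Note that all $n$ coordinates of $z$ appear here.
\end{dfn}

\begin{thm}\label{prox}
Let $f,f_1,\dots,f_r\in F^\times$. Suppose that every valuation $v$ trivial on $k(X)$ with $v(f)>\min_jv(f_j)$ is tight. Then
$$\int\log^+\frac{\max_j|f_j|}{|f|}\,d\mu_R=o(R).$$
\end{thm}
\begin{proof}
Let $\lambda$ be the integrand, and suppose that $\int\lambda\,d\mu_R\ge cR$ along a sequence. Apply Proposition \ref{val} with $\lambda_R=\lambda$. Almost every $v$ satisfies $v(f)=\min_jv(f_j)+1$, so it is tight, with some lattice $\Lambda_1$.

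Choose $i$ with $v(z_i')$ minimal. By \eqref{der}, the derivation $d/dz_i$ preserves the valuation ring of $v$ and its maximal ideal. It induces a derivation $D$ of the residue field with $D\bar z_i=1$ and $D\bar w^m=\bar w^mD(m\cdot\bar z)$ for $m\in\Lambda_1$. We compute $\delta$ at the residue point.

If $D$ does not kill $\bar z_{\Lambda_1}$, then Theorem \ref{ax} gives $\Lambda_0\subset\Lambda_1$ with $\delta(\Lambda_0)\le\delta(\Lambda_1)-1<0$. If it does, then $\bar z_i$ is transcendental over $k(\bar z_{\Lambda_1},\bar w_{\Lambda_1})$, and tightness gives $\delta(\Lambda_1)<0$. In either case, take $\Lambda\subseteq\Lambda_1$ of minimal rank with $\delta(\Lambda)<0$. Then $\Lambda\ne0$, and the locus $Z$ of $(\bar z_\Lambda,\bar w_\Lambda)$ over $k$ is minimally overdetermined.

There are only countably many pairs $(\Lambda,Z)$, so one of them occurs with positive probability. Fix it, and let $H$ be as in \S\ref{over}. There are $\alpha,p>0$ such that, with probability at least $p$, this pair occurs and $v(H_j)>\alpha$ for all $j$.

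Given $\epsilon>0$, take $q$, $C$, $B$ and $u$ from Proposition \ref{psh}. On the event just described, $v$ vanishes on $q$ and on the coordinates of $z_\Lambda$ and $w_\Lambda$. By weak convergence, for large $R$ in our subsequence there is a set $E_R\subset Y$ with $\tilde\mu_R(E_R)\ge p/2$ on which
$$\log\|H\|\le-\tfrac34\alpha\lambda,\qquad C\log B\le\tfrac14\alpha\lambda .$$
By (ii) we have $u\le-\alpha\lambda/2$ on $E_R$. Using (i) elsewhere, and \eqref{J}, we get
$$-\infty<\int u\,d\mu_0\le\int u\,d\mu_R\le O(\epsilon R)+o(R)-\tfrac14\alpha pcR .$$
The constant in $O(\epsilon R)$ depends only on $\Lambda$. For small $\epsilon$ this is absurd.
\end{proof}

\subsection{Counting}

\begin{pro}\label{count}
Let $Z\subset X\times T$ be closed, and suppose that each of its components either has dimension less than $n$ or does not dominate $X$. Then
$$\sum_{y\in Y_R,\ (z,w)(y)\in Z}G_R(y)=o(R).$$
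\end{pro}
\begin{proof}
We enlarge $k$ so that $Z$ is defined over it, and use Noetherian induction. We may assume that $Z$ is irreducible. If it does not dominate $X$, the sum is $O(\log R)$ by Lemma \ref{ldl}.

Otherwise, the closure of some projection $\pr_\Lambda Z$ is minimally overdetermined. Apply Proposition \ref{psh} to it. At each $y$ in our sum with $q(y)\ne0$, all the $H_j$ vanish. So by (ii), the Riesz measure of $u$ has an atom of mass at least $2\pi$ at $y$. By \eqref{J} and (i), these points contribute $O(\epsilon R)+o(R)$. The remaining points lie in the proper closed subset $Z\cap\{q=0\}$, and contribute $o(R)$ by induction. Now let $\epsilon\to0$.
\end{proof}

\begin{lem}\label{mult}
If $t$ is non-constant, the orders of its zeros on $Y$ are bounded.
\end{lem}
\begin{proof}
Let $y$ be a zero of order $r$. For small general $a$, the equation $t=a$ has $r$ solutions near $y$. They give $r$ isolated points of the set
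$$\{s\in\C^n:\ \|s\|<1,\ (z(y)+s,\,w(y)e^s,\,a)\in V'\}.$$
These sets belong to a single family definable in the o-minimal structure $\R_{\rm an}$ \cite{vdD86}. So the number of their isolated points is bounded.
\end{proof}

\section{Existence of solutions}\label{exist}

Now let $V$ be as in Theorem \ref{main}. Let $k_0$ be a countable algebraically closed field over which $V$, and in case (M2) the $P_i$, are defined.

\subsection{Deforming $V$}

Let $\hat V\subset X\times\C^{n+1}$ be the fibrewise cone over the closure of $V$ in $X\times\P^n$. According to the case, we consider the following equations in $(z,w,t)$, which depend on a parameter $a$:
\begin{align*}
&\text{(A)}&&w_i=p_i(1+a_it),\quad(z,p)\in V,&&a\in\C^n;\\
&\text{(M1)}&&(1,w)=p+ta,\quad(z,p)\in\hat V,&&a\in\C^{n+1};\\
&\text{(M2)}&&P_i(z,w)=a_it,\quad z\in X,&&a\in\C^d.
\end{align*}

Since $X$ is free, Theorem \ref{ax} shows that the graph of $\exp$ over $X$ is Zariski dense in $X\times T$. By Baire's theorem there is $z_0\in X$ such that $(z_0,w_0)=(z_0,e^{z_0})$ is generic in $X\times T$ over $k_0$. Choose $t_0\in\C$, and in the first two cases a point $p$ of the fibre over $z_0$, jointly generic over $k_0(z_0,w_0)$. Let $a$ be determined by the equations. A count of transcendence degrees shows that $a$ is generic over $k_0$, and that $(z_0,w_0,t_0)$ has transcendence degree $n+1$ over $k_0(a)$. Let $k$ be the algebraic closure of $k_0(a)$, and let $V'\subset\C^n\times T\times\P^1$ be the locus of $(z_0,w_0,t_0)$ over $k$.

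Over a dense open subset of $X$, the zeros of $t$ on $V'$ lie in $V$. Conversely, $V\times\{0\}\subset V'$. This is clear in the first two cases, where the equations define an irreducible variety. In case (M2), every component of $\{P=at\}$ has dimension at least $n+1$. So $V\times\{0\}$ lies in the closure of some component of the part $t\ne0$. These components are conjugate over $k_0(a)$, so it lies in the closure of each of them.

\begin{lem}
$V'$ contains a free curve $Y$.
\end{lem}
\begin{proof}
We first claim that $\dim\pr_\Lambda V'>s$ for every $\Lambda$ of rank $s\ge1$. By Lemma \ref{rot}, $\dim\pr_\Lambda V\ge s$. If equality holds, then the closure of $\pr_\Lambda V$ does not contain $\pr_\Lambda(z_0,w_0)$, whose transcendence degree over $k_0$ is at least $s+1$. The closure of $\pr_\Lambda V'$ is irreducible and contains both, which proves the claim.

Near $(z_0,w_0,t_0)$, the variety $V'$ has codimension $d$ in the smooth variety $X\times T\times\C$. So the set $\{(z,t):(z,e^z,t)\in V'\}$ has a component $Y$ of positive dimension through $(z_0,t_0)$.

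Suppose that the lattice $\Lambda$ of those $m$ with $m\cdot z$ constant on $Y$ has rank $s\ge1$. The Zariski closure of $Y$ in $V'$ has dimension at least $n-s+1$. This follows from Theorem \ref{ax} if $s<n$, and is trivial if $s=n$. But this closure lies in a fibre of $\pr_\Lambda$ and passes through a generic point of $V'$. So by the claim it has dimension at most $n-s$, a contradiction.
\end{proof}

In case (M1), let $\Delta$ again be the standard simplex.

\begin{lem}\label{tight}
Let $v$ be a valuation of $F$ trivial on $k(X)$. Suppose that $v(t)>0$ in case {\rm(A)}, and that $v(t)>\min_{m\in\Delta\cap\Z^n}v(w^m)$ in the other cases. Then $v$ is tight.
\end{lem}
\begin{proof}
It suffices to find $\Lambda_1$, with $v(w^m)=0$ for $m\in\Lambda_1$, such that $\bar w_{\Lambda_1}$ has transcendence degree at most $\rk\Lambda_1-d$ over $k(X)$.

In case (A), take $\Lambda_1=\{m:v(w^m)=0\}$. Each $w_i/p_i$ has residue $1$, so $\bar w_{\Lambda_1}=\bar p_{\Lambda_1}$. The values $v(p_i)$ span a $\Q$-space of dimension $n-\rk\Lambda_1$. Abhyankar's inequality for $k(V)/k(X)$ now gives the bound $e-(n-\rk\Lambda_1)=\rk\Lambda_1-d$.

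In case (M1), the projective points $(1:w)$ and $p$ have the same reduction, which lies on the closure of $W$. Suppose that exactly $j$ of its coordinates vanish. Let $\Lambda_1$, of rank $n-j$, be generated by the ratios of the other coordinates. The hypothesis gives the bound $e-j=\rk\Lambda_1-d$.

In case (M2), take $\Lambda_1=\{m:v(w^m)=0\}$, and consider the face of $\Delta$ on which $v(w^m)$ is minimal. After division by a monomial, the truncations of the $P_i$ to this face are Laurent polynomials in $w_{\Lambda_1}$. They vanish at the residue point because $P_i=a_it$. The hypothesis gives the bound.
\end{proof}

\subsection{The zeros of $t$}

\begin{pro}\label{zeros}
$\liminf_{R\to\infty}N_R(t)/R>0$.
\end{pro}
\begin{proof}[Proof in cases {\rm(M1)} and {\rm(M2)}]
Put $h=\max_{m\in\Delta}m\cdot\Re z$. If $m_0$ is an interior point of $\Delta$, then $h-m_0\cdot\Re z\ge c\|\Re z\|$ for some $c>0$. So \eqref{big} gives $\int h\,d\mu_R\ge c'R$ with $c'>0$. By \eqref{fmt}, Theorem \ref{prox} and Lemma \ref{tight},
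$$N_R(t)\ge\int\log|t|\,d\mu_R-O(1)\ge\int h\,d\mu_R-o(R).\qedhere$$
\end{proof}

\begin{proof}[Proof in case {\rm(A)}]
Theorem \ref{prox} and Lemma \ref{tight} give $\int\log^+|1/t|\,d\mu_R=o(R)$. Hence
\begin{equation}\label{defect}
N_R(t)=T_R(t)+o(R).
\end{equation}
Suppose that $T_R(t)=o(R)$ along a sequence. Apply Proposition \ref{val} with $\lambda_R=R$. The pair $(\zeta,[\xi])$ lies in a compact space, so we may assume that $(v,\zeta,[\xi])$ converges jointly in law. We write the limit with the same letters.

Almost surely $\zeta\in X_\infty$, and $\|\zeta\|<1$ by Lemma \ref{meas}. Also $v(1+a_it)=0$, so
$$-\Re\zeta=(v(w_i))_i=(v(p_i))_i\in\Trop(W).$$

Formula \eqref{levi} holds for the limit law with no error term. Apply it to the plurisubharmonic functions
$$\Psi=\bigl((\Re m\cdot\zeta)^2+\epsilon^2\bigr)^{1/2}\qquad\text{and}\qquad\Psi=\bigl(|f(\zeta)|^2+\epsilon^2\bigr)^{1/2},$$
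where $m\in\Z^n$ and $f\in k[\zeta]$. The left side stays bounded as $\epsilon\to0$. The Levi form of the first function equals $|m\cdot\xi|^2/4\epsilon$ where $\Re m\cdot\zeta=0$. That of the second equals $|df(\xi)|^2/2\epsilon$ where $f(\zeta)=0$. So almost surely, for all $m$ and $f$,
$$\Re m\cdot\zeta=0\ \Rightarrow\ m\cdot\xi=0,\qquad f(\zeta)=0\ \Rightarrow\ df(\xi)=0 .$$

Take such a point. Let $\tau$ be the complex span of a cone of $\Trop(W)$ containing $-\Re\zeta$. Since $\tau$ is rational, the first implication gives $\xi\in\tau$. The second says that $\xi$ is tangent to the locus $S\subseteq X_\infty$ of $\zeta$ over $k$. By (A), the projection $X_\infty\to\C^n/\tau$ is finite. Its restriction to $S$ is therefore unramified at the generic point $\zeta$. This forces $\xi=0$, whereas $\|\xi\|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $V\cap\Gamma$ lies in a proper closed subset of $V$. Each zero of $t$ on $Y$ then maps into this subset, or lies over a fixed proper closed subset of $X$. By Proposition \ref{count} and Lemma \ref{mult}, $N_R(t)=o(R)$. This contradicts Proposition \ref{zeros}.
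\end{proof}

\begin{proof}[Proof of the corollaries]
In Corollary \ref{cor1}, every surjective rational linear map $\C^n\to\C^d$ is finite on $X$. So $X$ is free, and (A) holds.

In Corollary \ref{cor2}, changing $X$ to $gX$ does not change $\Trop(W)$. The $d$-dimensional cone $gX_\infty$ meets finitely many given subspaces of dimension $n-d$ only in $0$, for $g$ in a non-empty Zariski open set. So (A) holds for such $g$.

In Corollary \ref{cor3}, let $V$ be the closure of the set of $(f(x),w)$ with $A(x)(1,w)^{\mathsf T}=0$, for general $x$. Its generic fibre is a finite union of linear spaces, and it satisfies (M1) by the condition on minors. The map $f$ is generically finite. So the points of $V\cap\Gamma$ over a suitable dense open subset of $X$ lift to solutions $x$, and these are Zariski dense.
\end{proof}

\section{Extensions of this work}\label{ext}

There are two natural ways to continue.

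\begin{itemize}
\item The first is to remove the assumption of general position. The deformation used in case (A), and the equality \eqref{defect}, need only that $V$ is rotund and $X$ is free. So for every such $V$, the solutions are Zariski dense unless $T_R(t)=o(R)$. What remains is the case in which $t$ grows more slowly than the fastest exponential on $Y$. This case does occur. The variety
$$w_1=1,\qquad z_2-z_3=\pi i+z_1^2/2\pi i,\qquad w_2+w_3=1$$
is rotund, its additive projection is free, and it does not meet $\Gamma$. It is not a counterexample to Zilber's conjecture, which also asks that no character $w^m$ with $m\neq0$ be constant on $V$. A proof of the full conjecture along these lines would have to use that hypothesis, and to treat several rates of growth at once.

\item The second is to replace $T$ by a semi-abelian variety. Theorem \ref{ax} has an analogue there, and it would be interesting to know whether Proposition \ref{psh} has one too.
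\end{itemize}

\end{document}
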